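\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
Two partitions of the same integer label a pair of similarity classes of nilpotent matrices over every field. Britnell and Wildon found that whether these classes contain commuting elements can depend on the field. We determine exactly which forms this dependence can take: for every finite system of polynomial equations with integer coefficients, there is a pair of partitions whose classes commute over a field $K$ if and only if the system has a solution in $K$. In particular, there are pairs which commute in just the characteristics belonging to any given finite set of primes, and pairs which commute in just the other characteristics. Over any field, deciding which nilpotent classes commute is equivalent to Hilbert's tenth problem for that field.
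\end{abstract}

\title[Fields over which nilpotent classes commute]
{On the fields over which two nilpotent classes commute}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{General introduction}

Let $K$ be a field, and let $N(\lambda)$ be the class of nilpotent matrices over $K$ whose Jordan block sizes are the parts of the partition $\lambda$. Following Britnell and Wildon \cite{BW}, two classes are said to \emph{commute} if some member of one commutes with some member of the other. This paper is about the fields over which a given pair $N(\lambda)$, $N(\mu)$ can commute.

It is shown in \cite[\S4.3]{BW} that, given a prime $p$ and $r\ge1$, there is an $n$ such that $N(n,n)$ and $N(n+1,n-1)$ commute over $\F_{p^a}$ precisely when $a>r$. These classes commute over all infinite fields, and Iarrobino and Khatami \cite[Remark 3.16]{IK} raised the question of whether the characteristic of an infinite field can ever matter. Bogdani\'c et al.\ \cite{BDKOS}, in classifying the classes which commute with $N(n,n)$, found pairs which commute over $\mathbf C$ but not over $\Q$. For other special cases see \cite{KK,Oblak}, and for a recent survey see \cite{Kosir}.

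The commuting of $N(\lambda)$ and $N(\mu)$ amounts to the solubility of a system of polynomial equations over $\Z$: if $J$ and $J'$ are the Jordan matrices in these classes, then we require matrices $g,h$ such that $gh=1$ and $J$ commutes with $gJ'h$. Our main result is that there is no other restriction.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a finite subset of $\Z[z_1,\dots,z_n]$. There exist partitions $\lambda$ and $\mu$, computable from $\Sigma$, such that for every field $K$ the classes $N(\lambda)$ and $N(\mu)$ commute over $K$ if and only if $\Sigma$ has a common zero in $K^n$.
\end{theorem}

The proof occupies three sections. In \S2 we show that a pair of partitions can express the existence of a chain of $K[[x,y]]$-modules on which only the action of $x$ is prescribed. In \S3 we use such chains to express conditions on a configuration of power series, and in \S4 we make these configurations carry out arithmetic. Consequences, including an answer to the question of Iarrobino and Khatami, are collected in \S5. The partitions we construct are enormous, and we make no claims about polynomial-time complexity.

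The idea of encoding arithmetic in a configuration goes back to von Staudt, and underlies the universality theorems of Mn\"ev \cite{Mnev} and Vakil \cite{Vakil}. The cyclic modules in \S2 correspond to ideals with two prescribed initial ideals. For homogeneous ideals, Hering and Maclagan \cite{HM} showed that the corresponding existence problem depends on the field.

\subsection{Background definitions}

\subsubsection*{Partitions.}
As in \cite{BW}, we write $\lambda(i)$ for the $i$-th part of $\lambda$ (zero if there is none), $|\lambda|$ for the sum of the parts, and $\lambda+\mu$ for the partition whose parts are those of $\lambda$ together with those of $\mu$. The partition with $m$ parts equal to $a$ is $(a^m)$. We allow parts to be listed in any order, and ignore zero parts.

\subsubsection*{Modules.}
Let $\OO=K[[x]]$, $S=\OO[y]$ and $R=K[[x,y]]$. Dimensions are taken over $K$. An unqualified \emph{module} is a finite-dimensional $R$-module, and $M^\vee$ is the $K$-dual of $M$. The \emph{$x$-type} of a finite-dimensional $\OO$-module is the partition associated with the action of $x$, and the \emph{$y$-type} of a module is defined similarly. So $N(\lambda)$ and $N(\mu)$ commute if and only if some module has $x$-type $\lambda$ and $y$-type $\mu$. The \emph{height} of a vector $e$ is $\dim\OO e$. We use the following standard facts.

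\begin{enumerate}
\item[(F1)] A cyclic $S$-module which is free of rank $k$ over $\OO/x^N$ is isomorphic to $S/(P,x^N)$, where $P$ is monic of degree $k$ and unique modulo $x^N$.
\item[(F2)] A free $\OO/x^N$-module of rank $k$ is injective over $\OO/x^N$. Its quotient by a submodule of $x$-type $\nu$ has $x$-type $(N-\nu(1),\dots,N-\nu(k))$.
\item[(F3)] A non-zero module $R/I$ has simple socle if and only if $I$ is generated by two elements (Serre; see \cite[Corollary 21.20]{Eisenbud}). A module with simple socle which is killed by $x^d$ and $y^d$ embeds in $R/(x^d,y^d)$.
\end{enumerate}

\subsubsection*{Intersection numbers.}
Let $v$ be the $x$-adic valuation, extended to an algebraic closure of $K((x))$. For $f,g\in S$ with $f$ monic, put
\[ [f,g]=\dim S/(f,g)=\sum_{f(r)=0}v(g(r)), \]
roots being counted with multiplicity. This \emph{intersection number} is additive over products in each argument, and is symmetric when $g$ is also monic. If $[f,g]\le C$ then $x^C\in(f,g)$, and $[f,g]$ depends only on $f$ and $g$ modulo $x^{C+1}$.

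\section{Cyclic modules and flags}

After two lemmas on modules with widely separated parts, we show in Proposition~\ref{prop:cyclic} that a pair of partitions can express the existence of two \emph{cyclic} modules whose direct sum has given types. From this we deduce Proposition~\ref{prop:flag}, which is the only result of this section needed later.

\subsection{Widely separated parts}

\begin{lemma}\label{lem:layers}
Let $E\ge1$. Let $A=\OO e_1\oplus\dots\oplus\OO e_t$ be a module in which $e_j$ has height $a_j$, where $a_j-a_{j+1}\ge3E^2$ for all $j$, and $a_{t+1}=0$. Let $A_1\subseteq A_0$ be submodules with $x^EA_1=0$ and $x^EA\subseteq A_0$.

The images of the spaces $\sum_{l\ge j}\OO e_l$ in $A/A_0$ form a chain of submodules, as do the spaces $A_1\cap\sum_{l\le j}\OO e_l$. The factors of both chains are cyclic over $\OO$. If the $j$-th factors have dimensions $g_j$ and $g_j^*$, then the $x$-type of $A_0/A_1$ has parts $a_j-g_j-g_j^*$. If $y^EA=0$, then $y$ kills all the factors.
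\end{lemma}

\begin{proof}
For $a_{j+1}\le N\le a_j-2E$ we have
\[ \ker x^N+A_0=\sum_{l>j}\OO e_l+A_0,\qquad
A_1\cap x^NA=A_1\cap x^NA_0=A_1\cap\sum_{l\le j}\OO e_l. \]
So the chains consist of submodules, and the factors are clearly cyclic. Since $x^NA/x^NA_0\cong A/(\ker x^N+A_0)$, we also have
\[ \dim x^N(A_0/A_1)=\sum_{l\le j}(a_l-N-g_l-g_l^*) \]
throughout this range. Hence exactly $j$ parts of the $x$-type of $A_0/A_1$ exceed $a_{j+1}$, and their sum is $\sum_{l\le j}(a_l-g_l-g_l^*)$. This gives the $x$-type.

On both $j$-th factors, $y$ acts as the coefficient $\phi_j$ of $e_j$ in $ye_j$. The matrix of $y$ is triangular modulo $x^{3E^2}$. So if $y^EA=0$ then $x^E$ divides $\phi_j$, and $y$ kills the factors.
\end{proof}

\begin{lemma}\label{lem:peel}
Let the module $P$ decompose over $\OO$ as $\OO e\oplus P_0$, where $e$ has height $a$ and $\dim P_0=D\le a/2$. Let $W=\ker x^D$ and $P^\flat=W/(W\cap x^DP)$, and let $s$ be the valuation of the coefficient of $e$ in $ye$. If $ks\le a-2D$ then
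\[ \dim y^kP=a-ks+\dim y^kP^\flat. \]
If also $y^kP^\flat=0$, then $y^kP$ is cyclic over $\OO$.
\end{lemma}

\begin{proof}
On $P/W\cong x^DP=\OO x^De$, the action of $y$ is multiplication by the stated coefficient. So $(y^kP+W)/W$ has dimension $a-D-ks$, and
\[ y^kP\cap W=y^kW+\OO y^kx^{a-D-ks}e. \]
Since $a-D-ks\ge D$, the last summand is $\OO x^{a-D}e=W\cap x^DP$. Both statements follow.
\end{proof}

Note that $P^\flat\cong P_0$ over $\OO$, and that the matrix of $y$ on $P^\flat$ is obtained by deleting the row and column belonging to $e$.

\subsection{Cyclic modules}

\begin{proposition}\label{prop:cyclic}
Let $r_1,\dots,r_t$ and $c_1,\dots,c_t$ be integers between $0$ and $2t$, with $r_1=c_1=2t$ and $\sum r_j=\sum c_j$. There exist partitions $\lambda,\mu$ such that, over any field, $N(\lambda)$ and $N(\mu)$ commute if and only if there are cyclic modules $G_1,G_2$ whose direct sum $H$ is killed by $x^t$ and $y^t$, and satisfies
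\[ \dim y^{j-1}H/y^jH=r_j,\qquad \dim x^{j-1}H/x^jH=c_j\qquad(1\le j\le t). \]
\end{proposition}

\begin{proof}
Put $E=8t$, and for $1\le j\le t$ put
\begin{gather*}
b_j=4t+2-2j,\qquad s_j=(10E)^{2t+2-j},\qquad s_j'=(10E)^{t+2-j},\\
\alpha_j=b_js_j+r_j,\qquad \beta_j=b_js'_j+c_j.
\end{gather*}
We take
\[ \lambda=(\alpha_1,\dots,\alpha_t)+\sum_j(b_j^{s_j'}),\qquad
\mu=(\beta_1,\dots,\beta_t)+\sum_j(b_j^{s_j}). \]

Suppose first that $M$ has $x$-type $\lambda$ and $y$-type $\mu$. Let $B=\sum\beta_j$, so that $\alpha_t\ge2B$. The module $y^{4t}M$ has dimension at most $B$, and so is killed by $x^B$. Hence $x^{4t}y^{4t}M\subseteq x^{4t}M\cap\ker x^B\subseteq x^BM$, and it follows that $x^Ey^EM=0$. Define
\[ G=M/(\ker x^E+\ker y^E),\qquad G^*=x^EM\cap y^EM. \]
Apply Lemma~\ref{lem:layers} with $A=x^EM$, $A_0=x^E\ker y^E$ and $A_1=G^*$, noting that $A/A_0\cong G$ and $G^*\subseteq A\cap\ker x^E\subseteq x^EA\subseteq A_0$. We find that each of $G$ and $(G^*)^\vee$ has a descending chain of $t$ factors which are killed by $y$ and cyclic over $K[[x]]$. We call these its \emph{rows}; their dimensions, from the top, are the $g_j$ and the $g_j^*$ respectively. By symmetry each also has a descending chain of $t$ \emph{columns}, killed by $x$ and cyclic over $K[[y]]$. In particular $x^t$ kills $G$ and $G^*$, so $g_j,g_j^*\le t$.

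We claim that $g_j+g_j^*=r_j$. The module $P=\ker y^E/(\ker y^E\cap y^EM)$ has $y$-type $\sum_j(b_j^{s_j})$, and $x^EP\cong A_0/A_1$. So its $x$-type consists of the parts $\alpha_j-g_j-g_j^*$, and further parts with sum at most $2t^2$. Apply Lemma~\ref{lem:peel} with $a=\alpha_1-g_1-g_1^*$; here $3D<s_1$. Since $x^DP$ has codimension $2D$ and $\dim y^{b_1-1}P=s_1$, we have $\dim y^{b_1-1}x^DP>D$, that is, $(b_1-1)s<a-2D$. The lemma therefore applies for all $k\le b_1-1$. Taking second differences, we see that the $y$-types of $P$ and $P^\flat$ have the same parts of size at most $b_1-2$. The other parts for $P^\flat$ have sum $b_1s_1-a\le2t$, yet each is at least $b_1-1>2t$. So there are none, and $a=b_1s_1$. This proves the claim for $j=1$, and we may repeat the argument with $P^\flat$. The analogous claim for columns holds by symmetry.

Since $r_1=2t$, the first row of $G$ has dimension $t$, and so $x^{t-1}e\notin yG$ for some $e$. Let $G=G^{(0)}\supseteq\dots\supseteq G^{(t)}=0$ be the column chain. If $x^ie$ did not generate $G^{(i)}/G^{(i+1)}$, then it would lie in $yG+G^{(i+1)}$, giving $x^{t-1}e\in yG$. Hence $G=Re$ and $G^{(i)}=x^iG$. Likewise the row chain consists of the submodules $y^jG$. The same holds for $(G^*)^\vee$, so we may take $G_1=G$ and $G_2=(G^*)^\vee$.

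Conversely, suppose that $G_1$ and $G_2$ are given. Let $A=\bigoplus\OO e_j$, where $e_j$ has height $\alpha_j$, and define
\[ ye_j=x^{s_j}e_j+e_{j+1}+x^{\alpha_{j-1}-\alpha_j}e_{j-1}, \]
omitting terms whose subscript is out of range. Both $A/x^tA$ and $\ker x^t$ are isomorphic to $R/(x^t,y^t)$. So there is a surjection $A\to G_1$, with kernel $A_0$ say, and an embedding $G_2^\vee\to A$, with image $A_1$. The chains in Lemma~\ref{lem:layers} are given by the images and the kernels of the powers of $y$. Therefore $P=A_0/A_1$ has $x$-type $(b_1s_1,\dots,b_ts_t)$.

Decompose $P$ into cyclic $\OO$-modules, and let $z\in A_0$ lift the $j$-th generator. Then $x^{2\alpha_j}z=0$, and so
\[ x^{\alpha_{j+1}}(y-x^{s_j})z\in x^{2\alpha_j}A\subseteq x^{\alpha_j}A_0, \]
where $\alpha_{t+1}=0$. Hence the $j$-th diagonal entry of $y$ on $P$ has valuation $s_j$. We deduce that $P$ has $y$-type $\sum_j(b_j^{s_j})$. Indeed, we may assume inductively that $P^\flat$ has $y$-type $\sum_{j\ge2}(b_j^{s_j})$. Lemma~\ref{lem:peel} gives the required value of $\dim y^kP$ for $k<b_1$. It also shows that $y^{b_1-2}P$ is $\OO$-cyclic of dimension $2s_1$, and that $y$ has rank $s_1$ on it; so $y^{b_1}P=0$. Since $y^t$ kills $G_1$ and $G_2$, it follows too that $y^EA=0$.

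Construct $A'\supseteq A_0'\supseteq A_1'$ in the same way from the $\beta_j$ and $s_j'$, with $x$ and $y$ exchanged. Let $M$ be the quotient of the fibre product $A\times_{G_1}A'$ by the diagonal copy of $G_2^\vee$. Since $x^EA'=0$ and $A/x^EA$ is free over $\OO/x^E$, the map $A\to G_1$ lifts to an $\OO$-linear map $A\to A'$, which kills $A_1$. This identifies the fibre product with $A\oplus A_0'$ over $\OO$. By (F2), applied to $\ker x^E\subseteq A$, the isomorphism $A_1'\to A_1$ extends to an $\OO$-linear map $A_0'\to A$. Hence $M\cong A\oplus A_0'/A_1'$ over $\OO$, and $M$ has $x$-type $\lambda$. By symmetry its $y$-type is $\mu$.
\end{proof}

\subsection{Flags}

\begin{definition}
A \emph{flag of type} $(\pi_1,\pi_2,\pi_3;\nu)$ is a chain of modules $0=M_0\subseteq M_1\subseteq M_2\subseteq M_3$ such that $M_k/M_{k-1}$ is cyclic of $x$-type $\pi_k$, while $M_3$ has $x$-type $\nu$ and socle of dimension at most $1$.
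\end{definition}

\begin{proposition}\label{prop:flag}
Let $|\pi_1|+|\pi_2|+|\pi_3|=|\nu|>0$. There exist partitions $\lambda,\mu$ with the following properties over any field. If there is a flag of type $(\pi_1,\pi_2,\pi_3;\nu)$, then $N(\lambda)$ and $N(\mu)$ commute. If they commute, then there are two flags whose types have componentwise sum $(\pi_1,\pi_2,\pi_3;\nu)$.
\end{proposition}

\begin{proof}
Put $d=|\nu|$, $X=x^d$, $Y=y^d$ and $\Lambda=R/(X,Y)$. Consider an ideal $I$ with
\begin{equation}\label{eq:sandwich}
(X,Y)^9\subseteq I\subseteq(X,Y)^8,
\end{equation}
and let $G=R/I$. The $\Lambda$-module $W=(X,Y)^8/I$ is generated by the images $w_k$ of $X^{8-k}Y^k$, for $0\le k\le8$. Any $\Lambda$-module with nine chosen generators arises in this way. Let $W_k=\sum_{l\le k}Rw_l$ and $W^k=\sum_{l\ge k}Rw_l$, and put $L_k=W_k/W_{k-1}$ and $L^k=W^k/W^{k+1}$. If $i=(8-k)d+s$ with $0\le s\le d$, then $x^iG\cap W=W_{k-1}+x^sRw_k$. From this and its mirror image we obtain, for $0\le s<d$,
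\begin{align*}
\dim x^iG/x^{i+1}G&=kd+\dim x^sL_k/x^{s+1}L_k, & i&=(8-k)d+s,\\
\dim y^jG/y^{j+1}G&=(8-k)d+\dim y^sL^k/y^{s+1}L^k, & j&=kd+s.
\end{align*}

Given two such ideals, write $\widehat L_k$ and $\widehat L^k$ for the direct sums of their corresponding factors, and consider these conditions:
\begin{enumerate}
\item[(a)] $\widehat L^k=0$ for even $k$, and $\widehat L^k\cong\Lambda^2$ for odd $k$;
\item[(b)] $\widehat L_0=\widehat L_8=0$, and $\widehat L_k\cong\Lambda^2$ for $k=1,3,5$;
\item[(c)] $\widehat L_2,\widehat L_4,\widehat L_6$ have $x$-types $\pi_1,\pi_2,\pi_3$, and $\widehat L_7$ has $x$-type $(d-\nu(1),\dots,d-\nu(2d))$.
\end{enumerate}
By the displayed formulae, they are equivalent to conditions on $H=G_1\oplus G_2$ of the form in Proposition~\ref{prop:cyclic}, with $t=8d$. Let $\lambda,\mu$ be the partitions given by that proposition.

Suppose that a flag of the given type exists. By (F3) we may assume that $M_3\subseteq\Lambda$. Let $m_k\in M_k$ generate $M_k/M_{k-1}$. Take $W$ to be free over $\Lambda$ on $w_1,w_3,w_5,w_7$, with $w_0=w_8=0$ and $w_{2k}=m_kw_7$ for $k=1,2,3$. This defines one ideal, and the same construction with all $m_k=0$ defines another. Together they satisfy (a)--(c), so the classes commute.

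Conversely, let $G_1,G_2$ be given by Proposition~\ref{prop:cyclic}, and let $G=R/I$ be either of them. We first prove \eqref{eq:sandwich}. For all $i,j\ge0$ we have
\begin{multline*}
\dim x^iG+\dim y^jG+ij-\dim G\\
=\dim(x^iG\cap y^jG)+\dim\bigl(I+(x^i,y^j)\bigr)/(x^i,y^j).
\end{multline*}
Denote this non-negative quantity by $\theta_G(i,j)$, and let $G_0=R/(X^2,Y^2)^4$. The prescribed dimensions give $\dim y^jH=2\dim y^jG_0$ and $\dim x^iH\le2\dim x^iG_0+d$ for all $i,j$. Hence $\theta_G(i,j)\le d$ whenever $\theta_{G_0}(i,j)=0$, and then $X$ and $Y$ kill both modules on the right-hand side. For even $k$ we may take $(x^i,y^j)=(X^{8-k},Y^k)$, and find that $(X,Y)X^{8-k}Y^k\subseteq I$. For odd $k$ we may take $(x^i,y^j)=(X^{9-k},Y^{k+1})$, and find that $I\subseteq(X^{9-k},Y^{k+1},X^{8-k}Y^k)$. These inclusions give \eqref{eq:sandwich}.

So (a)--(c) hold. For each of the two ideals, (a) shows that $W$ is free on $w_1,w_3,w_5,w_7$. Let $M_k$ be the image of $W_{2k}$ in $W/(Rw_1+Rw_3+Rw_5)\cong\Lambda$. Then $M_k/M_{k-1}$ is a quotient of $L_{2k}$. By (b),
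\[ \dim M_3=\dim W_6-3d^2=\dim L_2+\dim L_4+\dim L_6, \]
and so $M_k/M_{k-1}\cong L_{2k}$. Finally $\Lambda/M_3\cong L_7$, so by (c) and (F2) the two flags obtained have the required types.
\end{proof}

\section{Patterns and configurations}

In this section we translate the existence of certain flags into congruences between polynomials (Proposition~\ref{prop:pattern}). We then show that these congruences can be made to determine the valuations of all the differences between a list of power series (Proposition~\ref{prop:config}). For distinct elements of an ordered set, we put $\eps(c',c)=1$ if $c'<c$, and $\eps(c',c)=-1$ otherwise.

\subsection{Patterns}

\begin{definition}
A \emph{pattern} is a division of $\{1,\dots,T\}$ into two classes $\cA$ and $\cB$, together with integers $\delta_c>0$ and $d_c$ such that $\sum\delta_cd_c=0$. A \emph{solution} over $K$ is a list of monic polynomials $f_c\in S$, of degrees $\delta_c$, such that $[f_a,f_b]$ is finite for $a\in\cA$ and $b\in\cB$, and
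\begin{equation}\label{eq:pattern}
\prod_{c'}f_{c'}^{\eps(c',c)}\in x^{d_c}(S/f_c)^\times\quad\text{for every }c.
\end{equation}
Here $c'$ runs over the class not containing $c$, and the product is taken in $K((x))[y]/f_c$. The solution is \emph{$C$-bounded} if $f_c\equiv y^{\delta_c}\bmod x$ for all $c$, and $\sum_{c<c'}[f_c,f_{c'}]\le C$, the sum being over all pairs.
\end{definition}

\begin{proposition}\label{prop:pattern}
Given a pattern and an integer $C$, there exist partitions $\lambda,\mu$ with the following properties over any field. If the pattern has a $C$-bounded solution, then $N(\lambda)$ and $N(\mu)$ commute. If they commute, then the pattern has a solution.
\end{proposition}

We may increase $C$, so assume that $C>\sum\delta_c|d_c|$. Put $L_c=10^{T+2-c}C$, and
\[ \nu_0=\sum_c(L_c^{\delta_c}),\qquad
\pi_1=\sum_{a\in\cA}\bigl((L_a+d_a)^{\delta_a}\bigr),\qquad
\pi_2=\sum_{b\in\cB}\bigl((L_b+d_b)^{\delta_b}\bigr). \]
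The proof requires two lemmas.

\begin{lemma}\label{lem:smith}
Let $f=f_1\cdots f_m$, where $f_c\in S$ is monic of degree $\delta_c$ and $\sum_{c<c'}[f_c,f_{c'}]\le C$. Let $n_c-n_{c+1}>4C$ for all $c$, where $n_{m+1}=0$. If $g\in S$ satisfies
\[ g\prod_{c'\ne c}f_{c'}^{-\eps(c',c)}\in x^{n_c}(S/f_c)^\times\quad\text{for every }c, \]
then $S/(f,g)$ has $x$-type $\sum_c(n_c^{\delta_c})$.
\end{lemma}

\begin{proof}
Let $P_c=\prod_{c'<c}f_{c'}$ and $Q_c=\prod_{c'>c}f_{c'}$. Represent multiplication by $g$ on $S/f$ as a block matrix, using the $\OO$-bases $\{Q_cy^i: i<\delta_c\}$ in the source and $\{P_cy^i:i<\delta_c\}$ in the target. Write $g=\sum g_c$ according to the decomposition $K((x))[y]/f=\prod_cK((x))[y]/f_c$. The idempotents lie in $x^{-C}(S/f)$, and $Q_c^{-1}\in x^{-C}(S/f_c)$; so $g_c\in x^{n_c-2C}(S/f)$.

Now $g_c$ kills $Q_j$ for $j<c$, and is a multiple of $P_c$ over $K((x))$. So it contributes only to blocks $(i,j)$ with $i,j\ge c$. Its contribution to the block $(c,c)$ is multiplication by $gQ_c/P_c$ on $S/f_c$. Therefore the block $(i,j)$ of $g$ is divisible by $x^{\max(n_i,n_j)-2C}$, and the block $(c,c)$ is $x^{n_c}$ times an invertible matrix. Clearing the last row and column of blocks changes each remaining block $(i,j)$ by a multiple of $x^{n_i+n_j-4C-n_m}$, and this exponent exceeds $\max(n_i,n_j)$. The Smith normal form follows by induction.
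\end{proof}

\begin{lemma}\label{lem:solution}
Let $f',f''\in S$ be monic of degrees $\sum_{\cA}\delta_a$ and $\sum_{\cB}\delta_b$, and let $g\in S$. If
\[ M=S/(f'f'',g),\qquad M'=S/(f',g),\qquad M''=S/(f'',g) \]
have $x$-types $\nu_0$, $\pi_1$ and $\pi_2$ respectively, then the pattern has a solution.
\end{lemma}

\begin{proof}
We begin by defining the polynomials $f_c$. Put $e_c=2L_c$. By (F1) we have $x^{e_c}M/x^{e_c+5L_c}M\cong S/(P_c,x^{5L_c})$, where $P_c$ is monic of degree $\sum_{c'<c}\delta_{c'}$. Define $P_c'$ and $P_c''$ likewise from $M'$ and $M''$. Multiplication by $f''$ embeds $M'$ in $M$ with quotient $M''$, and
\[ \dim(M'\cap x^{e_c}M)/x^{e_c}M'=\dim x^{e_c}M-\dim x^{e_c}M'-\dim x^{e_c}M''\le C. \]
Hence $x^CP_c'P_c''$ kills $S/(P_c,x^{5L_c})$, and so $P_c\equiv P_c'P_c''\bmod x^{4L_c}$. Put also $e_{T+1}=0$, $P'_{T+1}=f'$ and $P''_{T+1}=f''$. Each of the modules $x^{e_c}M'/x^{e_c+3C}M'\cong S/(P_c',x^{3C})$ is a quotient of the next, and similarly for $M''$. So there are monic $f_c$ of degrees $\delta_c$ such that, for $c\le T+1$,
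\[ P_c'\equiv\prod_{a\in\cA,\,a<c}f_a,\qquad P_c''\equiv\prod_{b\in\cB,\,b<c}f_b\pmod{x^{3C}}. \]

Fix $c\le T$, and write $P',P''$ for $P_c',P_c''$. Modulo $x^{4L_c}$ we have $f'\equiv P'Q'$, $f''\equiv P''Q''$ and $g\equiv P'P''h$, for some $h$ and monic $Q',Q''$. Define
\[ I=(Q'Q'',h),\qquad I'=(Q',P''h),\qquad I''=(Q'',P'h). \]
In $M/x^{4L_c}M$, the submodule generated by $P'P''$ is isomorphic to $S/(I,x^{4L_c})$, and the quotient is free over $\OO/x^{4L_c}$. So the $x$-type of this submodule consists of the parts of $\nu_0$ with index at least $c$. These are less than $4L_c$, and by Nakayama's lemma $S/I$ has the same $x$-type. The corresponding statements hold for $I'$ and $I''$. By additivity,
\[ [Q',P'']+[Q'',P']=\dim S/I'+\dim S/I''-\dim S/I=\sum_{c'\ge c}\delta_{c'}d_{c'}\le C. \]
As this holds for every $c$, all the numbers $[f_a,f_b]$ are finite.

It remains to prove \eqref{eq:pattern}. By symmetry assume that $c\in\cB$. The last inequality, at $c$ and at $c+1$, gives $[f_c,P']\le C$ and $[f_c,Q']\le C$. Put $e=e_{c+1}$ and $k=L_c-e$. By (F1), applied to $x^e(S/I)$ and $x^e(S/I'')$,
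\[ (I:x^e)=(F,x^k),\qquad (I'':x^e)=(F'',x^{k+d_c}), \]
where $F,F''$ are monic of degree $\delta_c$. Since $P'P''F$ kills $x^eM/x^{e+3C}M$, we have $F\equiv f_c\bmod x^{3C}$; similarly $F''\equiv f_c$. Unique factorization in $S$ gives $(I:Q')=(Q'',h)=(I'':P')$, and therefore
\[ \bigl((F,x^k):Q'\bigr)=\bigl((F'',x^{k+d_c}):P'\bigr). \]
Choose $u\in S$ with $uQ'\equiv x^C\bmod F$. Then $x^{k-C}u$ lies in the left-hand side, so $uP'\in(F'',x^{C+d_c})$. Thus in $S/f_c$ the element $uQ'$ is $x^C$ times a unit, and $uP'$ is divisible by $x^{C+d_c}$. Both statements persist when $P'$ and $Q'$ are replaced by $\prod_{a<c}f_a$ and $\prod_{a>c}f_a$, to which they are congruent modulo $x^{3C}$. So the product in \eqref{eq:pattern} lies in $x^{d_c}(S/f_c)$. Exchanging the two sides shows that its inverse lies in $x^{-d_c}(S/f_c)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pattern}]
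Let $n=\sum\delta_c$ and $\pi_3=(1^n)$, and obtain $\nu$ from $\nu_0$ by adding $1$ to every part. Take $\lambda,\mu$ from Proposition~\ref{prop:flag}.

Given a $C$-bounded solution, let $f'=\prod_{\cA}f_a$ and $f''=\prod_{\cB}f_b$. Since $L_c\ge2C$, there exists $g\in S$ whose image modulo each $f_c$ is $x^{L_c}\prod_{c'\ne c}f_{c'}^{\eps(c',c)}$. By Lemma~\ref{lem:smith} and \eqref{eq:pattern}, the quotients of $S$ by $(f'f'',g)$, $(f',g)$ and $(f'',g)$ have $x$-types $\nu_0$, $\pi_1$ and $\pi_2$. As $f'f''\equiv y^n\bmod x$, the ring $M_3=S/(f'f'',xg)$ is a quotient of $R$, and it has simple socle by (F3). With $M_2=xM_3$ and $M_1=f''M_2$ we obtain a flag of type $(\pi_1,\pi_2,\pi_3;\nu)$.

Conversely, suppose that we have two flags whose types add up to this type. In each, $xM_3\subseteq M_2$. Summed over the two flags, both submodules have codimension $n$, so $M_2=xM_3$. Hence $M_3$ and $M_2$ are cyclic, and the $x$-types of the two modules $M_2$ add up to $\nu_0$. Since $\pi_1+\pi_2$ has $n$ parts, a similar count shows that $M_1/xM_1\to M_2/xM_2$ is injective for each flag.

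Consider one flag, with $M_2=R/I$. Let $m'$ and $m''$ be the minimal numbers of generators of $M_1$ and $M_2/M_1$ over $\OO$. By the Cayley--Hamilton theorem these modules are killed by monic polynomials $f'\equiv y^{m'}$ and $f''\equiv y^{m''}\pmod x$. The injectivity above and Nakayama's lemma give $M_1=f''M_2$. Also $f'f''\in I\subseteq(x,y^{m'+m''})$, so $f'f''\notin(x,y)I$. By (F3) we have $I=(f'f'',g)$ for some $g$, which we may take in $S$ by Weierstrass division. Then $M_1\cong S/(f',g)$ and $M_2/M_1\cong S/(f'',g)$.

Finally, replace $y$ by $y-1$ in the polynomials for the second flag. The two products $f'f''$ then generate the unit ideal of $S$. Multiply the two polynomials $f'$, multiply the two polynomials $f''$, and combine the two polynomials $g$ by the Chinese Remainder Theorem. The result satisfies the hypotheses of Lemma~\ref{lem:solution}.
\end{proof}

\subsection{Configurations}

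\begin{definition}
A \emph{diagram} is a finite ordered set, each of whose elements is either a \emph{point} or a \emph{node}. A \emph{configuration} on it over $K$ assigns $\phi_a\in\OO$ to each point $a$, and to each node a monic quadratic $F\in S$ with no $\phi_a$ as a root, in such a way that
\[ \rho_F=\prod_a(y-\phi_a)^{\eps(a,F)}\in x^{d_F}(S/F)^\times \]
for some integers $d_F$. Its \emph{invariants} are the $d_F$, together with
\[ \kappa(a,a')=v(\phi_a-\phi_{a'}),\qquad \sigma(a)=\sum_F\eps(F,a)\,v(F(\phi_a)). \]
A family of configurations on one diagram, over various fields, is \emph{uniform} if the polynomials $y-\phi_a$ and $F$ reduce to powers of $y$ modulo $x$, and their pairwise intersection numbers are finite and the same in every member.
\end{definition}

The members of a uniform family all have the same invariants.

\begin{proposition}\label{prop:config}
Given a non-empty uniform family, there exist a pattern and an integer $C$ with the following properties. If the family has a member over $K$, then the pattern has a $C$-bounded solution over $K$. If the pattern has a solution over $K$, then there is a configuration over $K$ with the same invariants as the family.
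\end{proposition}

\begin{proof}
Number the points $1,\dots,n$ in order. We shall choose a large integer $B$, and then a much larger integer $Z$. Immediately after the point $a$, insert $m_a=B^{n+1-a}$ new elements, called its \emph{satellites}. A \emph{block} is either a node, or a point with its satellites. Let $\cA$ consist of the points, and $\cB$ of the nodes and satellites.

Given a member of the family, attach to each node its quadratic, to $a$ the polynomial $y-\phi_a$, and to the $i$-th satellite of $a$ the polynomial $y-\phi_a-x^Z-x^{Z+i}$. All the intersection numbers are finite and independent of the member; let $C$ be their sum. Define $d_c$ by
\begin{equation}\label{eq:val}
\delta_cd_c=\sum_{c'}\eps(c',c)[f_{c'},f_c],
\end{equation}
with $c'$ in the class not containing $c$. This gives a pattern, and the polynomials form a $C$-bounded solution, since for linear $f_c$ the conditions \eqref{eq:pattern} and \eqref{eq:val} are equivalent.

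Now take any solution. It satisfies \eqref{eq:val}, and its points and nodes form a configuration with the correct numbers $d_F$. Summing \eqref{eq:val} over an initial segment gives minus the sum of $[f_a,f_b]$ over the pairs in $\cA\times\cB$ which the segment separates. If the segment is a union of blocks then this sum, computed in the family, is independent of $Z$. So there is a bound $C_0$, independent of $Z$, for $[f_a,f_b]$ whenever $a$ and $b$ lie in different blocks. If $b$ is a satellite of $a$, then \eqref{eq:val} at $b$ gives $[f_a,f_b]\ge Z-2nC_0$, which we may assume exceeds $C_0$. By the ultrametric inequality, $[f_{a'},f_b]=\kappa(a,a')$ for every point $a'\ne a$.

Let $\Delta$ denote the difference between an invariant of our configuration and that of the family. Summing \eqref{eq:val} over the block of $a$ gives
\[ \sum_{a'\ne a}\eps(a',a)(m_a+m_{a'})\Delta\kappa(a,a')+\Delta\sigma(a)=0. \]
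We show by induction on $a$ that all the differences here vanish. Those with $a'<a$ vanish by hypothesis, so
\begin{equation}\label{eq:base}
\sum_{a'>a}(m_a+m_{a'})\Delta\kappa(a,a')=\Delta\sigma(a).
\end{equation}
Each root $r$ of a node $F$ satisfies $\sum_{a'}\eps(a',F)v(r-\phi_{a'})=d_F$. If $v(r-\phi_a)$ exceeds every $\kappa(a,a')$ with $a'\ne a$, then $v(r-\phi_{a'})=\kappa(a,a')$ for these $a'$. So in all cases
\[ 0\le v(r-\phi_a)\le|d_F|+\sum_{a'\ne a}\kappa(a,a'). \]
Let $s=\sum_{a'>a}\kappa(a,a')$. It follows that there is a constant $C_1$, depending only on the family, such that $|\Delta\sigma(a)|\le C_1(s+1)$ and the left side of \eqref{eq:base} is at least $m_a(s-C_1)$. If $B\ge2C_1$ then $s\le2C_1+1$. So \eqref{eq:base} is a polynomial equation in $B$ whose coefficients are integers bounded independently of $B$. For $B$ large they all vanish. Since they include each $\Delta\kappa(a,a')$ and $\Delta\sigma(a)$, the induction is complete.
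\end{proof}

\section{Polynomial equations}

This section completes the proof of Theorem~\ref{thm:main}. In \S4.1 we replace $\Sigma$ by conditions on valuations which depend neither on the field nor on the choice of a zero. In \S4.2 we build a uniform family from the zeros of $\Sigma$, and in \S4.3 we recover a zero from any configuration with the same invariants.

\subsection{Programs}

\begin{definition}
A \emph{program} is a list $u_1,\dots,u_N$ of distinct non-zero polynomials over $\Z$. Each term is either an indeterminate, called an \emph{input}, or has one of the forms $u_i+u_j$, $u_i-u_j$ and $u_i+u_j+u_iu_j$, where $u_i,u_j$ are earlier terms. We put $u_0=0$.
\end{definition}

\begin{lemma}\label{lem:program}
There exist a program and positive integers $e_{ij}$ such that, for every field $K$, the set $\Sigma$ has a zero over $K$ if and only if the inputs can be given values in $x\OO$ for which
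\begin{equation}\label{eq:program}
v(u_i-u_j)=e_{ij}\qquad(0\le i<j\le N).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $n\ge1$. Take inputs $\xi_0,\dots,\xi_n$, and put $\zeta_j=(\xi_j-\xi_0^{j+1})/\xi_0^{n+2}$ for $1\le j\le n$. Consider the conditions
\[ v(\xi_j)=j+1,\qquad v(1+\xi_0\zeta_j^2)=0,\qquad v(\xi_0+f(\zeta))=1\quad(f\in\Sigma). \]
They imply that $\zeta\in\OO^n$, and that $\zeta$ reduces modulo $x$ to a zero of $\Sigma$. (The second condition adapts Julia Robinson's device for defining a valuation ring.) Conversely, if $z$ is a zero, then they are satisfied by
\begin{equation}\label{eq:inputs}
\xi_0=x,\qquad \xi_j=x^{j+1}+z_jx^{n+2}.
\end{equation}
After multiplication by $\xi_1$ and a power of $\xi_0$, each condition of the second or third kind prescribes $v(\Phi)$ for a polynomial $\Phi=\sum_{k=1}^r\pm m_k$. Here the $m_k$ are monomials divisible by $\xi_1$, not necessarily distinct.

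A program can form a product $\alpha\beta$ as the difference of the terms $\alpha+\beta+\alpha\beta$ and $\alpha+\beta$. For each $\Phi$ in turn, take new inputs $s_1,\dots,s_{r+1}$. Starting from $T_1=s_1$ and $A_0=\xi_0$, form
\[ T_k=T_{k-1}s_k,\qquad A_k'=A_{k-1}s_k,\qquad N_k=T_km_k,\qquad A_k=A_k'\pm N_k \]
for $k\le r$, with the signs as in $\Phi$. We obtain $N_k$ from $T_k$ by multiplying by one input at a time, beginning with $\xi_1$. Finally form $T_{r+1}=T_rs_{r+1}$, $X=A_rs_{r+1}$ and $Y=T_{r+1}\xi_0$. Any repeated terms are omitted. Since $X-Y=T_{r+1}\Phi$, the valuations in \eqref{eq:program} determine $v(\Phi)$.

Use the values \eqref{eq:inputs}, and call the inputs and the products \emph{atoms}. Give each $s_k$ as its value a fixed power of $x$, of greater valuation than all earlier atoms. It remains to show that the valuations in \eqref{eq:program} are then independent of $K$ and $z$. Every atom has leading coefficient $1$ and a fixed valuation. These valuations are distinct, except that $v(X)=v(Y)$ for each $\Phi$, because $v(A_k')=v(T_k)+1$ while the products leading to $N_k$ have increasing valuations starting at $v(T_k)+2$.

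Every term is a signed sum of distinct atoms. Only an atom $N_k$ can carry a minus sign, and its sign is determined by whether $A_k'$ is present. So in a difference of two terms, a coefficient $\pm2$ can occur only on some $N_k$, and then the atom $A_k'$, of smaller valuation, has coefficient $\pm1$. The only other terms involving $X$ or $Y$ are $A_r+s_{r+1}+X$ and $T_{r+1}+\xi_0+Y$. Hence every difference other than $\pm(X-Y)$ has a unique atom of least valuation, and its coefficient is $\pm1$. The valuation of $X-Y$ is fixed because that of $\Phi$ is.
\end{proof}

\subsection{A uniform family}

Fix the program of Lemma~\ref{lem:program}, and an integer $L$ greater than every $e_{ij}$. Put
\[ p_0=0,\quad p_1=x^{3L},\quad p_2=x^{4L},\qquad \chi_h(\psi)=\frac{\psi-p_h}{\psi-p_0}\quad(h=1,2). \]
If $\psi_i=-p_1/u_i$, then $\chi_1(\psi_i)=1+u_i$ and $\chi_2(\psi_i)=1+x^Lu_i$. Each step of the program other than an input can be written as $u_i+u_j+u_iu_j=u_k$ or as $u_i+u_j=u_k$. We associate with it the \emph{relation}
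\begin{equation}\label{eq:relation}
\chi_h(\psi_i)\chi_h(\psi_j)=\chi_h(\psi_k),
\end{equation}
of \emph{kind} $h=1$ or $h=2$ respectively. Number the relations $q=1,\dots,Q$.

Suppose that $\Sigma$ has a zero over $K$. Choose inputs satisfying \eqref{eq:program}, and define the other $u_i$ successively so that the relations hold exactly. This changes them only by multiples of $x^L$, so \eqref{eq:program} still holds. For the $q$-th relation \eqref{eq:relation}, put $D_q=8L+q$, and define $\omega_q$ and $\omega_q'$ by
\[ \chi_h(\omega_q)=x^{D_q}/p_h,\qquad \chi_h(\omega_q)\chi_h(\omega_q')\chi_h(\psi_k)=1. \]
Then $v(\omega_q-p_h)=v(\omega_q'-p_0)=D_q$. The product of $\chi_h$ over either of the lists
\[ W=(\psi_i,\psi_j,\omega_q,\omega_q'),\qquad W'=(\psi_k,\omega_q,\omega_q') \]
is $1$. The \emph{segment} of this relation is the sequence
\[ W,\ \text{node},\ W,\ \text{node},\ W',\ \text{node},\ W'. \]
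Let $\cU_h$ list all the entries other than nodes, with multiplicity, of the segments of kind $h$. Let $\cE$ list the elements $p_h$ and $p_h+x^t$, for $h=0,1,2$ and $70LQ\le t\le70LQ+6Q$. Our diagram is
\[ \cE,\quad\cU_2,\quad\text{segments of kind }1,\quad\text{segments of kind }2,\quad\cU_1,\quad\cE. \]
Each entry other than a node is a point $a$, and the power series entered there is its \emph{label} $\psi(a)$. Number the points consecutively, and put $Z_0=100LQ$ and $Z_1=10QZ_0$. Set $\phi_a=\psi(a)+x^{Z_1+a}$. To the $m$-th node, if it has kind $h$, assign the quadratic with roots
\[ r_0=p_0+x^{Z_0+m},\qquad r_1=p_h+x^{Z_0+m}. \]

\begin{lemma}\label{lem:family}
As $K$ and the zero of $\Sigma$ vary, these assignments form a uniform family of configurations.
\end{lemma}

\begin{proof}
We have $v(\psi_i)=3L-e_{0i}$ and $v(\psi_i-\psi_j)=3L+e_{ij}-e_{0i}-e_{0j}$. Every other label, and every root of a node, differs from some $p_h$ by an element of fixed valuation greater than $8L$, and for each $h$ these valuations are distinct. So all the intersection numbers are finite and fixed, and all the $\phi_a$ and roots lie in $x\OO$.

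Let $F$ be a node of kind $h$. Its roots satisfy
\begin{equation}\label{eq:near}
v(r_0-p_0),\ v(r_1-p_h)\ge12L+Q,\qquad v(r_i-\phi_a)\le Z_1-4L\quad(a\in\cE).
\end{equation}
Consider the factors of $\rho_F(r_1)/\rho_F(r_0)$. By \eqref{eq:near}, those from the two copies of $\cE$ cancel modulo $x^{4L}$. For any other point, and each $p\in\{p_0,p_1,p_2\}$, we have $v(\psi(a)-p)\le8L+Q$. Therefore
\begin{equation}\label{eq:ratio}
\frac{\rho_F(r_1)}{\rho_F(r_0)}=\gamma\prod_{a\notin\cE}\chi_h(\psi(a))^{\eps(a,F)},\qquad\text{where }v(\gamma-1)\ge4L.
\end{equation}
Each list $W$ or $W'$ of kind $h$ contributes $1$ to the product, and so does $\cU_h$. The segments of the other kind cancel against $\cU_{3-h}$, which lies on the opposite side of $F$. So the product is $1$. Evaluation at $r_0$ and $r_1$ identifies $S/F$ with the ring of pairs in $\OO^2$ which are congruent modulo $r_1-r_0$, and $v(r_1-r_0)\le4L$. Hence $\rho_F$ is a power of $x$ times a unit of $S/F$.
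\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{lemma}\label{lem:recover}
Suppose that the family of Lemma~\ref{lem:family} is non-empty. If a configuration over $K$ has the same invariants, then $\Sigma$ has a zero over $K$.
\end{lemma}

\begin{proof}
Redefine each label, including $p_0,p_1,p_2$, to be the value $\phi_a$ at the first point carrying it, and define $\chi_h$ by the same formula as before. Differences between labels keep their valuations, and $v(\phi_a-\psi(a))>Z_1$ for all $a$. We show that the roots of each node can be ordered so that \eqref{eq:near} holds.

The nodes have $6Q$ roots in all. If $a$ is in the first copy of $\cE$, then
\[ \sum_rv(r-\phi_a)=-\sigma(a)\le6Q(Z_0+3Q)\le Z_1-4L, \]
the bound being computed in the family. This gives the second part of \eqref{eq:near}.

For each root $r$, at most one of the three numbers $v(r-p_h)$ exceeds $4L$; let $D(r)$ be the largest. Of the $6Q+1$ values of $t$ used in $\cE$, choose one which is not equal to any $D(r)$. Let $a_h$ be the first point with original label $p_h+x^t$. Then $v(r-\phi_{a_h})=\min(t,v(r-p_h))$ for every $r$, so
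\[ 6Qt\le-\sum_{h=0}^2\sigma(a_h)\le\sum_r\bigl(\min(t,D(r))+8L\bigr), \]
where the first inequality is computed in the family. Hence $D(r)\ge t-48LQ\ge12L+Q$ for every root $r$. We say that $r$ is \emph{near} the $p_h$ which attains $D(r)$.

Let $F$ be a node in the $q$-th segment, of kind $h$, and let $a<a'$ be the points labelled $\omega_q$ in the lists adjacent to $F$. For any root $r$ of any node we have $v(r-\phi_a)=v(r-\phi_{a'})$; this is $D_q$ if $r$ is near $p_h$, and at most $4L$ otherwise. So $\sigma(a')-\sigma(a)=2v(F(\phi_a))$. Comparing with the family gives $v(F(\phi_a))>8L$, and so $F$ has a root near $p_h$. The same argument with $\omega_q'$ shows that it has a root near $p_0$. This establishes \eqref{eq:near}, and with it \eqref{eq:ratio}.

Since $x^{-d_F}\rho_F$ is a unit of $S/F$, the left side of \eqref{eq:ratio} differs from $1$ by an element of valuation at least $v(r_1-r_0)=(2+h)L$. Divide the equations \eqref{eq:ratio} for consecutive nodes of a segment. We find that the squares of the products of $\chi_h$ over $W$ and over $W'$ are both $1$ modulo $x^{(2+h)L}$. So the same is true of $w^2$, where
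\[ w=\chi_h(\psi_i)\chi_h(\psi_j)/\chi_h(\psi_k). \]
Put $u_i=(p_0-p_1)/(\psi_i-p_0)$ and $\eta=(p_2-p_0)/(p_1-p_0)$. The $u_i$ satisfy \eqref{eq:program}, and
\[ v(\eta)=L,\qquad\chi_1(\psi_i)=1+u_i,\qquad\chi_2(\psi_i)=1+\eta u_i. \]
In particular $w\equiv1\bmod x$, so $v(w+1)\le v(w-1)$ in every characteristic. Hence $v(w-1)\ge(2+h)L/2\ge hL$. For $h=1$ this says that $u_i+u_j+u_iu_j\equiv u_k\bmod x^L$, and for $h=2$ that $u_i+u_j\equiv u_k\bmod x^L$. So the $u_i$ agree modulo $x^L$ with the values which the program computes from the inputs among them. Those values therefore satisfy \eqref{eq:program}, and Lemma~\ref{lem:program} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Sigma$ generates the unit ideal of $\Z[z_1,\dots,z_n]$, take $\lambda=(4)$ and $\mu=(3,1)$. These classes commute over no field, since no polynomial in a Jordan block of size $4$ lies in $N(3,1)$.

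Otherwise $\Sigma$ has a zero over some field, and the family of Lemma~\ref{lem:family} is non-empty. Apply Proposition~\ref{prop:config} to this family, and Proposition~\ref{prop:pattern} to the resulting pattern. If $\Sigma$ has a zero over $K$, then the pattern has a $C$-bounded solution, and the classes commute. If the classes commute over $K$, then the pattern has a solution, so there is a configuration with the invariants of the family, and $\Sigma$ has a zero by Lemma~\ref{lem:recover}.

It is decidable whether $\Sigma$ generates the unit ideal, and all the integers chosen in the construction can be computed from $\Sigma$.
\end{proof}

\section{Dependence on the field}

We end with some consequences of Theorem~\ref{thm:main}. The first answers the question in \cite[Remark 3.16]{IK}.

\begin{corollary}
Let $\Pi$ be a finite set of primes. There is a pair of partitions whose classes commute over $K$ if and only if $\operatorname{char}K\in\Pi$, and a pair whose classes commute if and only if $\operatorname{char}K\notin\Pi$. Over algebraically closed fields, every pair behaves in one of these two ways for some $\Pi$.
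\end{corollary}

\begin{proof}
Let $m$ be the product of the primes in $\Pi$, and take $\Sigma=\{m\}$ or $\Sigma=\{mz-1\}$. The last statement holds because, by Chevalley's theorem, a scheme of finite type over $\Z$ has constructible image in $\operatorname{Spec}\Z$.
\end{proof}

The behaviour found in \cite{BW} is that of the single polynomial $1-z_1\prod_{a\le r}(z_2^{p^a}-z_2)$. The next result shows that a failure to commute need not be caused by the field being small.

\begin{corollary}
Let $p$ be a prime, and let $a_1,\dots,a_k$ be positive integers. There is a pair of partitions whose classes commute over $\F_{p^a}$ if and only if some $a_i$ divides $a$. For any number field $K_0$, there is a pair whose classes commute over a field $K$ of characteristic $0$ if and only if $K_0$ embeds in $K$.
\end{corollary}

\begin{proof}
For the first statement, take a polynomial in $\Z[z]$ which reduces modulo $p$ to a product of irreducibles of degrees $a_1,\dots,a_k$. For the second, take the minimal polynomial of an algebraic integer generating $K_0$.
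\end{proof}

\begin{corollary}
Let $K$ be a field. There is an algorithm to decide whether $N(\lambda)$ and $N(\mu)$ commute over $K$ if and only if there is an algorithm to decide whether a finite set of polynomials with integer coefficients has a common zero over $K$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} and the observation preceding it give computable reductions in the two directions.
\end{proof}

A negative solution to Hilbert's tenth problem over $\Q$ is announced in \cite{H10}. We have not checked that work, and none of our proofs uses it. Granting it, no algorithm decides which nilpotent classes of rational matrices commute.

Dependence on the characteristic can also be seen in small dimensions.

\begin{example}
The classes $N(6,6)$ and $N(5,4,3)$ commute if and only if $\operatorname{char}K\ne2$. An element of the centralizer of a member of $N(6,6)$ is given by a $2\times2$ matrix $Y$ over $\OO$, read modulo $x^6$. Let $Y$ have trace $\tau$ and determinant $\delta$, and suppose that it represents an element of $N(5,4,3)$. Then $v(\tau)\ge1$, and $v(\delta)=3$ since the nullity is $3$. The trace $\tau^5-5\tau^3\delta+5\tau\delta^2$ of $Y^5$ vanishes modulo $x^6$, so $v(\tau)\ge2$. Now $Y^2=\tau Y-\delta$ gives $Y^4\equiv-2\tau\delta Y\bmod x^6$, and as this is non-zero, $\operatorname{char}K\ne2$. Conversely, if $\operatorname{char}K\ne2$, then the powers of
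\[ \begin{pmatrix}0&1\\x^3&x^2\end{pmatrix} \]
have ranks $9,6,3,1,0$ over $K$, as required. The partition $(5,4,3)$ falls under case (P3) of \cite[Theorem 3]{BDKOS}, which therefore needs a restriction on the characteristic.
\end{example}

\end{document}
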